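\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\BP}[1]{BP\langle #1\rangle}
\newcommand{\OS}[2]{\underline{#1}_{\,#2}}
\newcommand{\PIC}{\mathcal{P}ic}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\coker}{coker}

\title{The Picard Space of Morava $E$-Theory}
\author{Claude}
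\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the homotopy type of the space of invertible $K(n)$-local modules over a Morava $E$-theory with algebraically closed residue field $k$, at every height $n$ and every odd prime $p$. We show that $GL_1(E)$ splits, as a double loop space, into the group $k^\times$, the additive space $\Omega^\infty E$, and a single space in the $\Omega$-spectrum of $\BP{n-1}$. This computes the group of twists of $E$-theory over an arbitrary space. When $p-1$ does not divide $n$, it also computes the Picard group of $K(n)$-local $E$-modules in $G$-spectra for every action of a finite group $G$ through the Morava stabilizer group. At the prime $2$ we obtain a fibration at all heights and a splitting at height $2$. For trivial actions of finite abelian $p$-groups we give explicit generators and orders at all primes and heights.
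\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Most computations of Picard groups in chromatic homotopy theory begin with the same object. This is the space $\PIC(E)$ of invertible $K(n)$-local modules over a Morava $E$-theory $E=E(k,\Gamma)$ of height $n$. If a finite group $G$ acts on $E$, then the Picard group of $K(n)$-local $E$-modules in $G$-spectra is
\[ \Pic_G(E)=\pi_0\,\PIC(E)^{hG}. \]
For a subgroup of the Morava stabilizer group this is $\Pic(E^{hG})$. For the trivial action it is $[BG,\PIC(E)]$. More generally, $[X,\PIC(E)]$ is the group of twists of $E$-theory over a space $X$.

The homotopy groups of $\PIC(E)$ are well understood. It has two components by Baker--Richter \cite{BR}, and each is a copy of $BGL_1(E)$. The difficulty lies in the $k$-invariants. Mathew--Stojanoska \cite{MS} showed that they agree with those of $\Sigma E$ in a range, and found a quadratic correction at the edge of that range. This was enough to compute $\Pic(E^{hG})$ at height $p-1$ \cite{HMS}, for $G=C_2$ at all heights \cite{HLS}, and for $G=C_4$ at height $2$, where Beaudry--Bobkova--Hill--Stojanoska \cite{BBHS} found a non-cyclic group. In those computations the spectral sequence gives an upper bound, which is attained by known invertible modules. The method does not describe the space $\PIC(E)$ itself.

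At height one there is such a description. By Madsen--Snaith--Tornehave \cite{MST},
\[ BGL_1(KU)\simeq K(\Z/2,1)\times K(\Z,3)\times BBSU_\otimes, \]
and Adams--Priddy \cite{AP} identify the last factor with its additive counterpart at each prime. At higher heights, Rezk's logarithm \cite{Rezk} identifies the $K(n)$-localization of the spectrum of units. Ando--Blumberg--Gepner \cite{ABG} construct a twist of $tmf$ over $K(\Z,4)$, and Sati--Westerland \cite{SW} construct one of $E$ over $K(\Z,n+2)$. Burklund--Schlank--Yuan \cite{BSY} determine the maps of spectra from $H\Z$ to the Picard spectrum. These results concern particular sources mapping to $\PIC(E)$, or a particular localization of it.

In this paper we determine the whole space at odd primes. Throughout, $k$ is an algebraically closed field of characteristic $p$, the spectra $BP$ and $\BP j$ are $p$-completed, and $\OS Md=\Omega^\infty\Sigma^dM$. We put
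\[ g=2(1+p+\dots+p^{n-1}). \]

\begin{thm}\label{thm:main}
Let $p$ be odd and $n\geq1$. There is an equivalence of double loop spaces
\[ GL_1(E)\simeq k^\times\times\OS{\BP{n-1}}{g}\times\OS E0 , \]
where the last two factors have their additive structures. Consequently, for every space $X$ there is an isomorphism of groups, natural in $X$,
\[ [X,\PIC(E)]\cong H^0(X;\Z/2)\oplus H^1(X;k^\times)\oplus \BP{n-1}^{g+1}(X)\oplus E^1(X). \]
\end{thm}

For $n=1$ the third summand is $H^3(X;\Z_p)$. So the factor which replaces $K(\Z,3)$ at height $n$ is $\OS{\BP{n-1}}{g+1}$. Since $K(\Z,n+2)$ is $K(n)$-acyclic, the twist of \cite{SW} factors through it.

The equivalence depends on choices. It can be made compatible with any finite subgroup of $\Aut(\Gamma)$ of order prime to $p$, and this has the following consequence.

\begin{cor}\label{cor:groups}
Let $p$ be odd, and let a finite group $G$ act on $E$ through a homomorphism $G\to\Aut(\Gamma)$ with kernel $N$ and image $\Delta$. Assume that $\Delta$ has order prime to $p$, which is automatic if $p-1$ does not divide $n$. Then $\Pic_G(E)$ has a subgroup of index $2$ isomorphic to
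\[ \Hom(G,k^\times)\oplus\big(\BP{n-1}^{g+1}(BN)\otimes\chi\big)^{\Delta}\oplus\pi_{-1}E^{hG}, \]
and the other coset contains $\Sigma E$. Here $\chi\colon\Delta\to\F_p^\times\subset\Z_p^\times$ is the character by which $\Delta$ acts on $\pi_gE$ modulo the maximal ideal.
\end{cor}

At the prime $2$ every height up to $n$ contributes a factor.

\begin{thm}\label{thm:two}
Let $p=2$.
\begin{enumerate}
\item For every $n\geq 1$ there is a fiber sequence
\[ K(k^\times,1)\times\OS E1\longrightarrow BGL_1(E)\longrightarrow Z_n \]
in which the first map is a loop map, $Z_n$ is connected, and there is an equivalence of spaces
\[ \Omega Z_n\simeq\Z/2\times\prod_{j=0}^{n-1}\OS{\BP j}{2^{j+2}-2}. \]
\item Let $n=2$, and let $z$ be the $2$-completed fiber of the realification map $\tau_{\geq2}ku\to\tau_{[1,4]}ko$. There is an equivalence of double loop spaces
\[ GL_1(E)\simeq k^\times\times\Omega^\infty z\times\OS E0 . \]
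\end{enumerate}
\end{thm}

Finally, for abelian groups a separate argument gives an explicit answer at all primes.

\begin{thm}\label{thm:abelian}
Let a finite abelian $p$-group $A$ act trivially on $E$.
\begin{enumerate}
\item If $p$ is odd, then $\Pic_A(E)\cong\Z/2\oplus\Hom(\Lambda^{n+1}A,\Q/\Z)$.
\item If $p=2$, then $\Pic_A(E)$ has order $2\,|\Lambda^{n+1}A|\prod_{j=1}^n|\Lambda^j(A/2)|$. It is generated by representation spheres and by twists pulled back from the spaces $K(\Z/2^r,n+1)$. If $A$ is elementary abelian, representation spheres suffice.
\end{enumerate}
\end{thm}

We do not determine whether the fibration of Theorem~\ref{thm:two} splits for $n\geq3$. We also make no claim of equivariance for $p$-subgroups of $\Aut(\Gamma)$, so our results do not compute $\Pic(E^{hG})$ for those groups.

The proof of Theorem~\ref{thm:main} avoids the Postnikov tower altogether. The identity component of $GL_1(E)$ has even homotopy and even homology, so it behaves like the spaces studied by Wilson \cite{W1,W2}; compare Hopkins--Hunton \cite{HH}. Equivalences between such spaces are detected on the image of the mod $p$ Hurewicz homomorphism. In certain degrees this image carries an operation $\varphi$, the Pontryagin $p$th power. We show that when $\varphi$ is injective it determines the double loop structure. For the additive and multiplicative structures of $E$ the operation is, respectively,
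\[ a\longmapsto\epsilon v_ja\qquad\text{and}\qquad a\longmapsto a^p+\epsilon v_ja \]
on $E_*/(p,\dots,v_{j-1})$, for $1\leq j\leq n$ and a constant $\epsilon\in\F_p^\times$. The kernel of the second map accounts for the whole difference between the two structures. At odd primes it is nonzero only for $j=n$. For $n=p=2$, the two maps of the second kind are the same as those which appear as unstable $d_3$ and $d_7$ differentials for $C_2$ in \cite{BBHS}.

Two ideas are taken from earlier work. The use of even cells to construct double loop maps is as in Chadwick--Mandell \cite{CM}. The connection between $\OS{\BP{n-1}}g$ and height $n$ is due to Chatham--Hahn--Yuan \cite{CHY}. Together with the chromatic Nullstellensatz \cite{BSY}, their theorem gives a map from this space to the units of $E$-theory over a large field. What we add is that the map descends to $k$, that it splits, and that its complement is additive.

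\subsection*{Organization}
Section~\ref{sec:prelim} fixes notation and recalls Wilson's theorems. In Section~\ref{sec:h} we compute Hurewicz images and use them to construct double loop maps. In Section~\ref{sec:units} we compute $\varphi$ for the units of $E$. Theorems~\ref{thm:main} and~\ref{thm:two} and Corollary~\ref{cor:groups} are proved in Section~\ref{sec:split}. Section~\ref{sec:abelian}, which proves Theorem~\ref{thm:abelian}, can be read independently.

\section{Preliminaries}\label{sec:prelim}

\subsection{Units and Picard groups}
Write
\[ E_*=W(k)[\![u_1,\dots,u_{n-1}]\!][u^{\pm1}],\qquad |u|=2, \]
and let $\m\subset E_0$ be the maximal ideal. Let $v_j\in BP_*$ be the Hazewinkel generators, with $v_0=p$, and let $I_j=(v_0,\dots,v_{j-1})$. We fix a map of homotopy ring spectra $BP\to E$ and choose coordinates so that $v_j\equiv u_ju^{p^j-1}$ modulo $I_j$ for $1\leq j<n$. The class $v_n$ is a unit.

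A $K(n)$-local $E$-module in $G$-spectra means a cofree one whose underlying spectrum is $K(n)$-local. These form the homotopy fixed points of the category of $K(n)$-local $E$-modules, which gives the formula $\Pic_G(E)=\pi_0\PIC(E)^{hG}$.

\begin{notation}
Let $e_+=\tau_{\geq0}E$, and let $e_\times$ be the fiber of the reduction map $gl_1(E)\to Hk^\times$. Thus $\pi_0e_\times=1+\m$ and $\pi_de_\times=E_d$ for $d>0$.
\end{notation}

The spectrum $e_\times$ is $p$-complete and $k^\times$ is uniquely $p$-divisible. So $e_\times$ maps by an equivalence to the $p$-completion of $gl_1(E)$, and there is an $\Aut(\Gamma)$-equivariant splitting
\begin{equation}\label{eq:teich}
gl_1(E)\simeq Hk^\times\times e_\times .
\end{equation}
The group $1+\m$ is torsion-free if $p$ is odd, and has torsion subgroup $\{\pm1\}$ if $p=2$. Translation by $1$ identifies the identity components of $\Omega^\infty e_+$ and $\Omega^\infty e_\times$ as pointed spaces.

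For connective spectra $y'$ and $y$, a \emph{double loop map} $\Omega^\infty y'\to\Omega^\infty y$ is the double looping of a pointed map $\OS{y'}2\to\OS y2$. These maps can be added, using the infinite loop structure of the target.

\subsection{Wilson spaces}
Homology has coefficients in $\F_p$. A graded group is \emph{even} if it vanishes in odd degrees. Put $g_{-1}=0$ and $g_j=2(1+p+\dots+p^j)$, so that $g=g_{n-1}$. For $j\geq1$ we have
\begin{equation}\label{eq:numerology}
g_{j-1}+|v_j|=pg_{j-1}=g_j-2 .
\end{equation}

\begin{thm}[Wilson \cite{W1,W2}]\label{thm:wilson}
Let $d$ be even. If $d\leq0$, replace all spaces by their identity components.
\begin{enumerate}
\item The homology $H_*(\OS{BP}d)$ is even. It is a polynomial algebra if $d>0$.
\item If $d\leq g_j$, the map $\OS{BP}d\to\OS{\BP j}d$ has a section.
\end{enumerate}
\end{thm}

In particular, $\OS{\BP j}d$ has even homology for even $d\leq g_j$. If $j\geq1$ and $d\leq g_{j-1}$, then $\OS{\BP j}d\to\OS{\BP{j-1}}d$ has a section, and so
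\begin{equation}\label{eq:wilson}
\OS{\BP j}d\simeq\OS{\BP{j-1}}d\times\OS{\BP j}{d+|v_j|}.
\end{equation}

\begin{lem}\label{lem:extend}
Let $Y$ be a simply connected space whose homotopy groups are even, torsion-free and $p$-complete. If $H_*(X,X')$ is even, then every map $X'\to Y$ extends over $X$. The same holds for spectra which are bounded below.
\end{lem}

\begin{proof}
Let $\pi$ be torsion-free and $p$-complete. By induction on $r$, the groups $H^*(X,X';\pi/p^r)$ are even, and so the transition maps between them are onto. Hence $H^*(X,X';\pi)$ is even. The obstructions lie in the groups $H^{i+1}(X,X';\pi_iY)$, which therefore vanish.
\end{proof}

\section{The Hurewicz homomorphism $h$}\label{sec:h}

In this section we show that the mod $p$ Hurewicz homomorphism $h$ controls double loop maps between spaces with even homotopy and even homology.

\subsection{The Hurewicz image for $BP$ and $E$}
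The two results on $BP$ below are contained in the Hopf ring computation of Ravenel--Wilson \cite{RW}; see also \cite{BJW}. We deduce them from Theorem~\ref{thm:wilson}.

\begin{notation}
For $m\geq1$, let $J_m\subset BP_*$ be the ideal generated by those $v_r$, $r\geq0$, for which $m\geq g_r-1$. For $j\geq 1$ we have $J_{g_{j-1}}=J_{pg_{j-1}}=I_j$.
\end{notation}

\begin{prop}\label{prop:hBP}
Let $m\geq1$. For every $d$, the map
\[ h\colon BP_{m-d}=\pi_m\OS{BP}d\to H_m(\OS{BP}d) \]
vanishes on $J_m$. If $d$ is even, its kernel consists exactly of the elements of $J_m$. The same description of the kernel holds for $\OS{\BP j}d$ when $d\leq g_j$ is even.
\end{prop}

\begin{proof}
Write $h_m(a)$ for the Hurewicz image of $a\in BP_*$, regarded as a map from $S^m$. It is additive in $a$. The pairings $\OS{BP}d\wedge\OS{BP}{d'}\to\OS{BP}{d+d'}$ show that if $h_m(a)=0$, then $h_{m'}(ab)=0$ for all $b$ and all $m'\geq m$. So for the first claim it is enough to prove that $h_{g_r-1}(v_r)=0$. This is clear for $r=0$.

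Let $r\geq1$ and $m=g_{r-1}-1$. By induction, $h_m$ vanishes on $I_r$. Let $\sigma\in BP^m(S^m)$ be the generator, and write the $p$-series as $[p](x)=\sum a_ix^i$. The map
\[ \sigma\cdot[p](x)=\sum_{i=1}^{p^r}(a_i\sigma)\cdot x^i\colon\ S^m\wedge\mathbb{C}P^{p^r}\to\OS{BP}{m+2} \]
is zero on reduced homology, because it factors through the suspension of the $p$th power map of $\mathbb{C}P^\infty$. Its source is a suspension, so the induced map is the sum of the maps induced by the terms. For $i<p^r$ we have $a_i\in I_r$, so those terms induce zero. The last term factors through the top cell, which has dimension $m+2p^r=g_r-1$. Hence $h_{g_r-1}(a_{p^r})=0$. Since $a_{p^r}\equiv v_r$ modulo $I_r$, the first claim follows.

Now let $d\leq g_j$ be even. Since $BP_*\to\BP j_*$ is onto, $h$ vanishes on the image of $J_m$ in $\pi_m\OS{\BP j}d$. It remains to show that the rank of $h$ is at least the number of monomials in $v_1,\dots,v_j$ of degree $m-d$ which lie outside $J_m$. We use induction on $j$ and on $m-d$, the case $m\leq d$ being clear.

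Suppose that $m>d$ and that there is such a monomial. It is divisible by some $v_r$ with $1\leq r\leq j$ and $m\leq g_r-2$. Then $v_j\notin J_m$, and $d\leq m-|v_r|\leq g_{j-1}$ by \eqref{eq:numerology}. So \eqref{eq:wilson} applies. By induction, its first factor accounts for the monomials not divisible by $v_j$, and its second factor accounts for the others. The statement for $BP$ follows by taking $j$ large.
\end{proof}

\begin{lem}\label{lem:power}
Let $j\geq1$ and $d=g_{j-1}$, and let $\iota\in\pi_d\OS{BP}d$ be the generator. There is a constant $\epsilon=\epsilon_j\in\F_p^\times$ such that $h(\iota)^p=\epsilon\,h(v_j\iota)$ in the Pontryagin ring $H_*(\OS{BP}d)$.
\end{lem}

\begin{proof}
The class $h(v_j\iota)$ is primitive of degree $pd$. We have $v_j\notin J_{pd}$ and $v_j\in J_{pd+1}$. So by Proposition~\ref{prop:hBP} this class is nonzero, and its homology suspension in $H_*(\OS{BP}{d+1})$ is zero. Since $H_*(\OS{BP}d)$ is polynomial, the bar spectral sequence collapses and the suspension is injective on indecomposables. Thus $h(v_j\iota)$ is a decomposable primitive, and hence a $p$th power \cite[\S4]{MM}. Finally, $H_d(\OS{BP}d)$ is spanned by $h(\iota)$.
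\end{proof}

\begin{prop}\label{prop:hE}
The identity component $Y$ of $\OS E0$ has even homology. For $m\geq1$, the kernel of $h\colon E_m\to H_m(Y)$ is $E_m\cap J_mE_*$.
\end{prop}

\begin{proof}
Let $K$ be a finite connected pointed complex. By Landweber exactness, $\widetilde E^*(K)=E^*\otimes_{BP^*}\widetilde{BP}{}^*(K)$. So every pointed map $K\to Y$ factors as
\[ K\to\prod_i\OS{BP}{d_i}\to\OS E0, \]
where the product is finite, the $d_i$ are even, and the second map is $BP_*$-linear on homotopy groups. Every homology class of $Y$ comes from such a complex $K$, so $H_*(Y)$ is even.

If $h(a)=0$, then $a$ factors through a finite complex $K$ in which its Hurewicz image already vanishes. Applying Proposition~\ref{prop:hBP} to the product shows that $a\in J_mE_*$. Conversely, for $b\in E_d$ there is a $BP$-linear map $\Sigma^dBP\to E$ sending the generator to $b$. So $h$ vanishes on $J_mE_*$ by the same proposition.
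\end{proof}

\subsection{Spectra of Wilson type}

\begin{defn}
A simply connected space is of \emph{Wilson type} if its homotopy groups are even, torsion-free and $p$-complete, and its homology is even. A connective spectrum $y$ is of Wilson type if $\pi_0y$ is torsion-free and $p$-complete and the identity component $Y$ of $\Omega^\infty y$ is of Wilson type. We put
\[ S_0(y)=\pi_0y/p,\qquad S_m(y)=S_m(Y)=\operatorname{im}\big(h\colon\pi_mY\to H_mY\big)\quad(m>0). \]
\end{defn}

The functor $S$ takes finite products to direct sums.

\begin{lem}\label{lem:detect}
A pointed map $f\colon Y'\to Y$ of spaces of Wilson type is an equivalence if it induces an isomorphism on $S_m$ for all $m>0$. A double loop map between the zeroth spaces of spectra of Wilson type is an equivalence if it induces an isomorphism on $S_m$ for all $m\geq0$.
\end{lem}

\begin{proof}
Kernels and cokernels of maps of $p$-complete groups are derived $p$-complete, so they vanish if they vanish modulo $p$. For a map of torsion-free groups which is an isomorphism modulo $p$, both do vanish modulo $p$. This deals with $\pi_0$, and it remains to prove the first statement.

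Let $m$ be even, and suppose that $f$ is an isomorphism on $\pi_i$ for $i<m$. By the relative Hurewicz theorem, $\coker(\pi_mf)/p\cong H_m(Y,Y')$. The resulting surjection $\pi_mY\to H_m(Y,Y')$ is zero, because $S_m(f)$ is onto. So $\pi_mf$ is onto.

Now $\pi_{m+1}(Y,Y')=\ker(\pi_mf)$, and so $\ker(\pi_mf)/p\cong H_{m+1}(Y,Y')$. This group injects into $H_m(Y')$, because $H_{m+1}(Y)=0$. Its image is $h(\ker\pi_mf)$, which lies in $\ker S_m(f)=0$. So $\pi_mf$ is injective.
\end{proof}

Let $y$ be of Wilson type and let $a\in\pi_dy$, where $d=g_{j-1}$ and $j\geq1$. By Lemma~\ref{lem:extend}, $a$ extends to a map of spectra $\Sigma^dBP\to y$. Lemma~\ref{lem:power} then shows that $h(a)^p$ lies in $S_{pd}(y)$. So the Pontryagin $p$th power defines linear maps
\[ \varphi\colon S_{g_{j-1}}(y)\to S_{pg_{j-1}}(y),\qquad j\geq1, \]
and these commute with double loop maps.

\begin{defn}
A \emph{$\varphi$-module} is an even, non-negatively graded $\F_p$-vector space $S$ with linear maps $\varphi\colon S_{g_{j-1}}\to S_{pg_{j-1}}$ for $j\geq1$. It is \emph{free} if these maps are injective.
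\end{defn}

The numbers $g_{j-1}$ and $pg_{j-1}$, for $j\geq1$, are pairwise distinct. So a free $\varphi$-module has a homogeneous subset $B$ such that the elements $b\in B$, together with the $\varphi(b)$ which are defined, form a basis. A map out of it may be prescribed arbitrarily on $B$.

\begin{prop}\label{prop:realize}
Every free $\varphi$-module is isomorphic to $S(t)$ for a spectrum $t$ of Wilson type. If $y'$ and $y$ are of Wilson type and $S(y')$ is free, then every map of $\varphi$-modules $S(y')\to S(y)$ is induced by a double loop map $\Omega^\infty y'\to\Omega^\infty y$.
\end{prop}

\begin{proof}
For even $d\geq0$, let $j$ be least such that $d+2\leq g_j$, and put $t_d=\Sigma^d\BP j$. Then $t_d$ is of Wilson type, and $\Omega^\infty\Sigma^2t_d$ also has even homology.

We claim that $S(t_d)$ is free on the bottom class. Since $j$ is least, $d\geq g_{j-1}$. A monomial divisible by $v_r$, where $1\leq r\leq j$, therefore lies in $\pi_mt_d$ for some $m\geq g_{r-1}+|v_r|=g_r-2$. It belongs to $J_m$ unless equality holds, and equality forces $d=g_{j-1}$ and the monomial to be $v_j$. The claim now follows from Proposition~\ref{prop:hBP} and Lemma~\ref{lem:power}.

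Given a free $\varphi$-module with generating set $B$, let $t$ be the $p$-completion of $\bigoplus_{b\in B}t_{|b|}$. Completion changes neither the homotopy groups modulo $p$ nor the homology of the simply connected spaces involved. So $t$ is of Wilson type, $S(t)$ is free on $B$, and $\OS t2$ has even homology. This proves the first statement.

The wedge of the bottom cells $S^{|b|+2}$ maps to $\OS t2$ injectively on homology, so the relative homology is even. By Lemma~\ref{lem:extend}, any choice of classes in the groups $\pi_{|b|}y$ is realized by a map $\OS t2\to\OS y2$. This proves the second statement when $y'=t$. In general, choose $t$ with $S(t)\cong S(y')$ and realize this isomorphism by a double loop map. It is an equivalence by Lemma~\ref{lem:detect}, which reduces us to the case $y'=t$.
\end{proof}

\section{The Hurewicz image of the units of $E$}\label{sec:units}

We now compare the $\varphi$-modules of $e_+$ and $e_\times$. By Proposition~\ref{prop:hE}, the spectra $e_+$ and $\tau_{\geq1}e_\times$ are of Wilson type, and so is $e_\times$ if $p$ is odd. For $m>0$, the group $S_m$ of each of them is the degree $m$ part of $E_*/J_m$, which we write as $E_m/J_m$. It vanishes for $m>pg$.

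\begin{prop}\label{prop:formula}
Let $1\leq j\leq n$ and $d=g_{j-1}$. The operation $\varphi\colon E_d/I_j\to E_{pd}/I_j$ is given by
\[ \varphi_+(a)=\epsilon v_ja\quad\text{for }e_+,\qquad\qquad\varphi_\times(a)=a^p+\epsilon v_ja\quad\text{for }\tau_{\geq1}e_\times. \]
\end{prop}

\begin{proof}
The first formula follows by applying the $BP$-linear map $a\colon\Sigma^dBP\to E$ to Lemma~\ref{lem:power}.

For the second, let $a_i\in E^0((S^d)^p)$ be the pullback of $a$ along the $i$th projection. After translation to the zero component, $\varphi_\times(a)$ is the image of the fundamental class of $(S^d)^p$ under the map to $\OS E0$ which represents
\[ \prod_{i=1}^p(1+a_i)-1=\sum_{\emptyset\neq T\subseteq\{1,\dots,p\}}\ \prod_{i\in T}a_i . \]
This map is the composite
\[ (S^d)^p\longrightarrow\prod_TS^{d|T|}\xrightarrow{\ \prod a^{|T|}\ }\prod_T\OS E0\xrightarrow{\ +\ }\OS E0 , \]
where the first map is made of the projections onto the smash products indexed by the sets $T$. A product of the cohomology generators of the spheres $S^{d|T|}$ pulls back to the top class exactly when the sets $T$ involved form a partition of $\{1,\dots,p\}$. Hence
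\[ \varphi_\times(a)=\sum_{\{T_1,\dots,T_r\}}h(a^{|T_1|})*\dots*h(a^{|T_r|}), \]
where the sum is over all partitions and $*$ is the additive Pontryagin product. There are no signs, since $d$ is even.

The cyclic group of order $p$ permutes the partitions, and the summands are constant on orbits. The only fixed partitions are the one with a single block and the one with $p$ blocks. These contribute $h(a^p)$ and $h(a)^{*p}=\varphi_+(a)$.
\end{proof}

\begin{prop}\label{prop:odd}
Let $p$ be odd, and let $\Delta\subset\Aut(\Gamma)$ be a finite subgroup of order prime to $p$. The kernel $\kappa$ of $\varphi_\times$ has order $p$ and lies in degree $g$. There is a $\Delta$-equivariant isomorphism of $\varphi$-modules
\[ S(e_\times)\cong\kappa\oplus S(e_+), \]
and $S(e_+)$ is free.
\end{prop}

\begin{proof}
Multiplication by $v_j$ is injective on $E_*/I_j$, so $S(e_+)$ is free. For $j<n$, after dividing by powers of $u$, the map $\varphi_\times$ becomes
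\[ a\longmapsto a(a^{p-1}+\epsilon u_j)\qquad\text{on }k[\![u_j,\dots,u_{n-1}]\!]. \]
It is injective, because $p-1\geq2$ and so $-\epsilon u_j$ is not a $(p-1)$st power. For $j=n$ it is a separable additive polynomial of degree $p$ on $k$. So it is onto, with kernel $\kappa$ of order $p$.

The ring $\F_p[\Delta]$ is semisimple. For $j=n$, this shows that $\varphi_\times$ is the direct sum of $\kappa\to0$ and an isomorphism onto $E_{pg}/\m$. The map $\varphi_+$ is an isomorphism onto the same module, so we have the required isomorphism in degrees $g$ and $pg$. For $j<n$, the maps $\varphi_+$ and $\varphi_\times$ are injective and have the same source. It therefore suffices to show that their cokernels are isomorphic. We must also compare the groups $S_0$.

\emph{The case $j=n-1$.} Write $s=u_{n-1}$ and $d=g_{n-2}$. Looking at leading terms, we see that $a\mapsto a^p+\epsilon sa$ maps $s\,k[\![s]\!]$ bijectively onto $s^2k[\![s]\!]$. Modulo $s$ it is the bijection $a\mapsto a^p$ of $k$. So $\coker\varphi_\times$ is the line $(s)/(s^2)$ in degree $pd$. Multiplication by $v_{n-1}$ identifies $E_d/\m$ with this line. The $p$th power identifies $E_d/\m$ with $E_{pd}/\m=\coker\varphi_+$. Both identifications are $\F_p[\Delta]$-linear.

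\emph{The case $j\leq n-2$.} Here we count multiplicities. Let $\omega\colon\Delta\to k^\times$ be the character of $E_2/\m$. Each $v_r$ is invariant modulo $I_r$. So $\omega^{p^n-1}=1$, and we may choose $u$ and $u_r$ to be eigenvectors with characters $\omega$ and $\omega^{1-p^r}$. The only characters occurring in $E_{2i}/p$ are then the $\omega^{i'}$ with $i'\equiv i$ modulo $p-1$. Since $\gcd(p^{n-1}-1,p^n-1)=p-1$, each of these occurs infinitely often among the factors of
\[ P_i=\prod_{p\nmid m}k\cdot u^iu_{n-1}^m . \]
So every simple $\F_p[\Delta]$-module which occurs in $E_{2i}/p$ occurs in $P_i$ with multiplicity $|k|^{\aleph_0}$, the cardinality of $E_{2i}/p$. It follows that any quotient of $E_{2i}/p$ which surjects onto $P_i$ is isomorphic to $P_i$. Take $2i=pg_{j-1}$. Reducing modulo $I_{n-1}$ and discarding the $p$th powers shows that both cokernels surject onto $P_i$. Hence they are isomorphic.

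\emph{The groups $S_0$.} If $n=1$, both $(1+\m)/p$ and $E_0/p$ are $k$ with the trivial action. Let $n\geq2$, so that the count just made applies to $P_0$ and gives $E_0/p\cong P_0$. The $\m$-adic filtration shows that the simple modules occurring in $(1+\m)/p$ also occur in $E_0/p$. Moreover, $(1+\m)/p$ surjects onto $(1+u_{n-1}k[\![u_{n-1}]\!])/p$, which has a complete filtration whose quotients are the factors of $P_0$. So $(1+\m)/p\cong P_0$ as well.
\end{proof}

Now let $p=2$. Since $-1$ is not a square in $1+\m$, the subgroup $\{\pm1\}$ has a complement. Choose one, and let $e_\times'\to e_\times$ be the corresponding pullback along $e_\times\to H\pi_0e_\times$. The spectrum $e'_\times$ is of Wilson type.

\begin{prop}\label{prop:even}
Let $p=2$. There is an isomorphism of $\varphi$-modules
\[ S(e_\times')\cong\F_2\{v_1,\dots,v_n\}\oplus S(e_+), \]
where the first summand is the kernel of $\varphi_\times$, and $S(e_+)$ is free.
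\end{prop}

\begin{proof}
We have $g_{j-1}=|v_j|$ and $\varphi_\times(a)=a(a+v_j)$. Since $E_*/I_j$ is a domain, the kernel is $\{0,v_j\}$. The source is infinite-dimensional over $\F_2$, so dividing by the kernel does not change its dimension. It remains to compare the dimensions of the cokernels and of the groups $S_0$.

For $j=n$ both cokernels vanish, and for $j\leq n-2$ the count above applies. For $j=n-1$, the map $a\mapsto a^2+sa$ takes $s^2k[\![s]\!]$ onto $s^3k[\![s]\!]$, and its image meets $k\cdot s$ trivially. So its cokernel has cardinality $|k|$, as does that of $\varphi_+$. Both groups $S_0$ have cardinality $|k|$ if $n=1$, and $|k|^{\aleph_0}$ if $n\geq2$.
\end{proof}

\begin{rem}
The proofs of Propositions~\ref{prop:hE} and~\ref{prop:formula} also apply to $MU^\wedge_p$. For odd $p$, the map $a\mapsto a^p+\epsilon v_ja$ is injective on $MU_*/I_j$ for every $j$, and all the vector spaces involved are finite-dimensional. So Proposition~\ref{prop:realize} and Lemma~\ref{lem:detect} show that $SL_1(MU^\wedge_p)$ is equivalent, as a double loop space, to the identity component of $\Omega^\infty MU^\wedge_p$.
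\end{rem}

\section{The splitting of the Picard space}\label{sec:split}

Proposition~\ref{prop:realize} provides the additive factor of $GL_1(E)$. The purpose of this section is to realize the kernel of $\varphi_\times$ and to put the factors together.

\subsection{Odd primes}
We use the following two results.

\begin{thm}[Chatham--Hahn--Yuan {\cite[Theorem 1.13]{CHY}}]\label{thm:CHY}
Let $W$ be the $g$th space in the $\Omega$-spectrum of the $p$-local form of $\BP{n-1}$, and let $x$ generate $\pi_gW$. The commutative ring spectrum $R=\Sigma^\infty_+W[x^{-1}]$ satisfies $L_{K(n)}R\neq0$.
\end{thm}

\begin{thm}[Burklund--Schlank--Yuan \cite{BSY}]\label{thm:BSY}
Every nonzero $K(n)$-local commutative $E$-algebra has a map of commutative $E$-algebras to $E_L=E(L,\Gamma)$, for some algebraically closed extension $L$ of $k$.
\end{thm}

By Proposition~\ref{prop:hBP} and \eqref{eq:numerology}, the $\varphi$-module $S(\Sigma^{g_j}\BP j)$ is a single copy of $\F_p$ in degree $g_j$. In particular, $\varphi$ vanishes on it.

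\begin{prop}\label{prop:w}
Let $p$ be odd. There is a double loop map $w\colon\OS{\BP{n-1}}g\to\Omega^\infty e_\times$ which takes $S(\Sigma^g\BP{n-1})$ isomorphically onto $\kappa$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:CHY} and the K\"unneth formula, $L_{K(n)}(E\wedge R)$ is nonzero. So Theorem~\ref{thm:BSY} gives a map of commutative ring spectra $R\to E_L$. Let $y=\tau_{\geq1}gl_1(E)$ and $y_L=\tau_{\geq1}gl_1(E_L)$. By adjunction and $p$-completion we obtain a map of spectra
\[ w_L\colon\Sigma^g\BP{n-1}\to y_L \]
which takes the bottom class to the image of $x$ in $\pi_gE_L$. This image is a unit, so it is nonzero in $S_g(y_L)=\pi_gE_L/\m$. It is killed by $\varphi$. The roots of $a^p+\epsilon v_na$ are defined over $k$, so it generates $\kappa\subset S_g(y)\subset S_g(y_L)$.

It now suffices to find a double loop map $\Omega^\infty y_L\to\Omega^\infty y$ which is a retraction. We claim that $S(y_L)/S(y)$ is free. Let $a\in S_{g_{j-1}}(y_L)$, regarded as a power series with coefficients in $L$, and suppose that $\varphi_\times(a)$ has coefficients in $k$. For every $\sigma\in\Aut(L/k)$, the difference $\sigma a-a$ then lies in the finite group $\ker\varphi_\times$. So each coefficient of $a$ has a finite orbit and is algebraic over $k$. Hence $a\in S(y)$, which proves the claim.

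It follows that $S(y)$ has a free complement in $S(y_L)$. By Proposition~\ref{prop:realize}, the inclusion of this complement is induced by a double loop map $\Omega^\infty t\to\Omega^\infty y_L$. By Lemma~\ref{lem:detect}, the resulting double loop map $\Omega^\infty y\times\Omega^\infty t\to\Omega^\infty y_L$ is an equivalence. Projection to the first factor gives the retraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:odd} and~\ref{prop:realize}, there is a double loop map $\alpha\colon\OS E0\to\Omega^\infty e_\times$ which identifies $S(e_+)$ with a complement of $\kappa$. Then
\[ w+\alpha\colon\OS{\BP{n-1}}g\times\OS E0\longrightarrow\Omega^\infty e_\times \]
induces an isomorphism on $S$, and is an equivalence by Lemma~\ref{lem:detect}. Together with \eqref{eq:teich}, this gives the first statement. Delooping once, and using $E_{-1}=0$, we obtain an equivalence of loop spaces
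\[ BGL_1(E)\simeq K(k^\times,1)\times\OS{\BP{n-1}}{g+1}\times\OS E1 . \]
The summand $H^0(X;\Z/2)$ is provided by $\Sigma E$, which has order $2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
The group $\Aut(\Gamma)$ lies in a division algebra of degree $n$ over $\Q_p$. So it has elements of order $p$ only if $p-1$ divides $n$.

The group $\Delta$ acts on $\kappa$ by $\chi$. Let it act on $y'=\Sigma^g\BP{n-1}\times e_+$ in the homotopy category, by the scalar $\chi$ on the first factor and in the given way on the second. By Proposition~\ref{prop:odd}, we may choose $\alpha$ so that $w+\alpha$ induces a $\Delta$-equivariant map on $S$.

Let $f\colon\Omega^\infty\Sigma^2y'\to\Omega^\infty\Sigma^2e_\times$ be its double delooping. The pointed homotopy classes of such maps form a $\Z_p$-module, so we can form
\[ \bar f=\frac1{|\Delta|}\sum_{\delta\in\Delta}\delta\circ f\circ\delta^{-1}. \]
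Precomposition is additive, and so is postcomposition with an infinite loop map. Hence $\bar f$ commutes with $\Delta$ up to homotopy. On homotopy groups it is the average of the conjugates of $f$, so it induces the same map as $f$ on $S$. Thus $\bar f$ is an equivalence.

Since $\Delta$ has order prime to $p$ and $N$ acts trivially on $E$, we obtain
\[ \pi_{-1}(e_\times)^{hG}\cong\big(e_\times^{1}(BN)\big)^\Delta\cong\big(\BP{n-1}^{g+1}(BN)\otimes\chi\big)^\Delta\oplus E^1(BN)^\Delta , \]
and the last summand is $\pi_{-1}E^{hG}$. The first factor of \eqref{eq:teich} contributes $H^1(G;k^\times)=\Hom(G,k^\times)$. This computes $\pi_0BGL_1(E)^{hG}$, which is the kernel of the map $\Pic_G(E)\to\Pic(E)=\Z/2$. That map takes $\Sigma E$ to the generator.
\end{proof}

\subsection{The prime $2$}
By Propositions~\ref{prop:even} and~\ref{prop:realize}, there is a double loop map
\[ \alpha\colon\OS E0\to\Omega^\infty e'_\times\to\Omega^\infty e_\times \]
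which identifies $S(e_+)$ with a complement of $\F_2\{v_1,\dots,v_n\}$. On $\pi_0$ it is an isomorphism onto a complement of $\{\pm1\}$.

\begin{proof}[Proof of Theorem~\ref{thm:two}]
For (1), let $Z_n$ be the fiber of the double delooping of $\alpha$. It is connected, and \eqref{eq:teich} gives the stated fiber sequence. By Lemma~\ref{lem:extend}, for $0\leq j<n$ the class $v_{j+1}$ extends to a map of spaces $\OS{\BP j}{g_j}\to\Omega^\infty e_\times$. Here $g_j=2^{j+2}-2$. Multiplying these maps with $\alpha$ gives
\[ \OS E0\times\Big(\{\pm1\}\times\prod_{j=0}^{n-1}\OS{\BP j}{g_j}\Big)\longrightarrow\Omega^\infty e_\times . \]
This is a bijection on components, and an equivalence on each component by Lemma~\ref{lem:detect}. It is compatible with the action of $\OS E0$ through $\alpha$. Passing to homotopy orbits identifies the factor in parentheses with $\Omega Z_n$.

For (2), we first describe $z$. Realification is onto on $\pi_2$ and an isomorphism on $\pi_4$. So $\pi_0z=\Z/2$, and the identity component of $\Omega^\infty z$ fibers over $K(\Z_2,2)$ with fiber $\OS{\BP1}6$. This fibration has a section by Lemma~\ref{lem:extend}, so its total space is a product. Hence $\tau_{\geq1}z$ is of Wilson type, and $S(\tau_{\geq1}z)$ consists of one copy of $\F_2$ in each of the degrees $2$ and $6$.

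Next we map $\Omega^\infty z$ to the units. Since $k$ is algebraically closed, $\Gamma$ is the formal group of a supersingular elliptic curve, and there is a map of commutative ring spectra $tmf\to E$. By the string orientation of Ando--Hopkins--Rezk \cite{AHR}, the $J$-homomorphism $\tau_{\geq1}ko\to\Sigma gl_1(tmf)$ is null on $\tau_{\geq8}ko=\tau_{\geq5}ko$. So the $J$-homomorphism for $E$ factors through a map $\tau_{[1,4]}ko\to\Sigma e_\times$. The composite
\[ BSU=\Omega^\infty\Sigma^2\tau_{\geq2}ku\longrightarrow\Omega^\infty\Sigma^2\tau_{[1,4]}ko\longrightarrow\Omega^\infty\Sigma^3e_\times \]
is null, because $BSU$ has even cells and the target has only odd homotopy groups. Choose a nullhomotopy. Passing to fibers and completing at $2$ gives a double loop map $w\colon\Omega^\infty z\to\Omega^\infty e_\times$. The same nullhomotopy determines a multiplicative orientation $MU\to E$, as in \cite{CM}.

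To compute $w$ on homotopy groups, restrict it to $O/U$, the fiber of $BU\to BO$. After completion, $\pi_m(O/U)\to\pi_mz$ is an isomorphism for $m=0,2,6$. An element of $\pi_m(O/U)$ is a stable complex bundle $\xi$ on $S^m$ with a real trivialization, and $w$ sends it to the ratio of the two resulting Thom classes. For $m=0$, the generator goes to $-1$. For $m>0$, the Pontryagin--Thom construction shows that the ratio is $1\pm a$, where $a\in E_m$ is the image of the bordism class of $S^m$ with normal structure $\xi$.

The generators for $m=2$ and $m=6$ have $c_1=\pm2$ and $c_3=\pm2$. Their Milnor numbers are therefore $s_1=\pm2$ and $s_3=3c_3=\pm6$, so both bordism classes are polynomial generators of $\pi_*MU_{(2)}$. The first is $v_1$ modulo $2$. The second is $v_2$ modulo $(2,v_1)$, since every decomposable element of degree $6$ is divisible by $v_1$. These residue classes do not depend on the orientation.

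So $w+\alpha\colon\Omega^\infty z\times\OS E0\to\Omega^\infty e_\times$ is an isomorphism on $\pi_0$ and on $S_m$ for all $m>0$. It is an equivalence by Lemma~\ref{lem:detect}, and \eqref{eq:teich} finishes the proof.
\end{proof}

\section{The Picard group for abelian groups}\label{sec:abelian}

In this section, $p$ is any prime and all groups act trivially on $E$. For a finite abelian $p$-group $A$, put $P(A)=[BA,BGL_1(E)]$, so that $\Pic_A(E)=\Z/2\oplus P(A)$. We bound $P(A)$ from above in terms of roots of unity, and then show that the bound is attained.

We first recall some character theory from \cite{HKR}. Let $\G$ be the $p$-divisible group of $E$, and let $F$ be an algebraic closure of the fraction field of $E_0$. Choose a basis of the Tate module $T$ of $\G$ over $F$. For a finite abelian $p$-group $D$ with dual $D^*$, the ring $E^*(BD)$ is even and finite free over $E^*$, and $\Spec E^0(BD)=\Hom(D^*,\G)$. An element of $E^0(BD)$ is determined by its values on the set of $F$-points, which is $T\otimes D=D^n$. The value at $x\in D^n$ of the image of an element of the Burnside ring is its mark at the subgroup generated by the entries of $x$.

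Let $q$ be a power of $p$. By Hopkins--Lurie \cite[\S\S3.4, 5.3]{HL}, there is a map
\[ \gamma_q\colon K(\Z/q,n+1)\to BGL_1(E) \]
with the following property; see also \cite{SW}. The pullback of the unit $\Omega\gamma_q$ along the cup product $(B\Z/q)^n\to K(\Z/q,n)$ is an alternating pairing $\G[q]^n\to\mu_q$, and it identifies $\Lambda^n(T/q)$ with $\mu_q(F)$. In particular, the Galois group of $F$ over $E_0$ acts on $\mu_q(F)$ through the determinant of its action on $T$. By Drinfeld \cite[\S4]{Dr}, this Galois group surjects onto $GL(T)$.

\begin{prop}\label{prop:roots}
The group of $q$th roots of unity in $E^0(BD)$ has a filtration
\[ U^0\supseteq U^1\supseteq\dots\supseteq U^{n+1}=1, \]
where $U^j$ consists of the elements taking the value $1$ on all tuples with fewer than $j$ nonzero entries. Evaluation on the tuples $(x_1,\dots,x_j,0,\dots,0)$ embeds $U^n$ in $\Hom(\Lambda^nD,\mu_q)$. For $j<n$, it embeds $U^j/U^{j+1}$ in $\Hom(\Lambda^jD,\{\pm1\})$ if $p=2$, and this quotient is trivial if $p$ is odd.
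\end{prop}

\begin{proof}
Let $a$ be a $q$th root of unity, regarded as a function $D^n\to\mu_q(F)$. It is Galois equivariant, so
\begin{equation}\label{eq:det}
a(Mx)=a(x)^{\det M}\qquad\text{for }M\in GL_n(\Z_p).
\end{equation}

We first show that $a$ is affine in each variable. Choose a valuation ring $\mathcal O\subset F$ dominating the localization of $E_0$ at $(p)$. Since $v_1$ is a unit there, the connected part of $\G$ over $\mathcal O$ is $\mu_{p^\infty}$. Its Tate module is a rank one summand $T_0\subset T$. All points of $\Spec E^0(BD)$ over $F$ are defined over $\mathcal O$. So the restriction of $a$ to a coset of $T_0\otimes D$ is a root of unity $b$ in the ring $\mathcal O[D^*]$ of functions on $\Hom(D^*,\mu_{p^\infty})$.

We apply Higman's classical argument to $b$. Its coefficient at $\psi\in D^*$ is
\[ \frac1{|D|}\sum_{x\in D}b(x)\psi(x)^{-1}. \]
This lies in $\mathcal O\cap\Z[\zeta,1/p]$ for a root of unity $\zeta$ of $p$-power order. There is only one prime of $\Z[\zeta]$ above $p$, so it is an algebraic integer. An average of roots of unity which is an algebraic integer is zero unless the roots are all equal. Some coefficient is nonzero, so $b$ is a constant multiple of a character. By \eqref{eq:det}, the same holds for every rank one summand of $T$, which proves that $a$ is affine in each variable.

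So $a$ is uniquely a product $\prod_{I\subseteq\{1,\dots,n\}}a_I$, where $a_I$ depends only on the variables indexed by $I$ and is a homomorphism in each of them. If $i\notin I$, scale the $i$th variable by $\lambda\in\Z_p^\times$ in \eqref{eq:det}. This gives $a_I=a_I^\lambda$. Thus, for a proper subset $I$, the function $a_I$ is trivial if $p$ is odd and takes values in $\{\pm1\}$ if $p=2$.

The element $a$ lies in $U^j$ exactly when $a_I=1$ for all $|I|<j$. In that case, permutation matrices show that the $a_I$ with $|I|=j$ are all determined by $a(x_1,\dots,x_j,0,\dots,0)$. This function is multilinear. It is also alternating: if two entries are equal, an elementary matrix replaces one of them by zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
We use induction on the number of cyclic factors of $A$. Write $A=C\times D$, where $C$ is a cyclic factor of least order $q$. Then $D/q$ is free over $\Z/q$. We have $P(A)=P(D)\oplus P'$, where $P'$ is the kernel of restriction to $D$.

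Let $Y$ be the identity component of $\Map(BD,BGL_1(E))$, so that $P'=[BC,Y]$. We have $\pi_1Y=E^0(BD)^\times$ and $\pi_sY=E^{1-s}(BD)$ for $s\geq2$. The latter group is zero for even $s$ and torsion-free for odd $s$. So $H^s(C;\pi_sY)=0$ for all $s\geq2$. It follows that in the tower $\Map(BC,\tau_{\leq s}Y)$, $s\geq 1$, all maps are injective on $\pi_0$ and surjective on $\pi_1$. There is then no $\lim^1$ term, and monodromy around a generator of $C$ embeds $P'$ in the group $U^0$ of Proposition~\ref{prop:roots}.

We now realize each of the groups in that proposition. Let $t\in H^1(C;\Z/q)$ be a generator, and let $\psi_1,\dots,\psi_n\in\Hom(D,\Z/q)$. The pullback of $\gamma_q$ along the cup product $t\psi_1\cdots\psi_n$ lies in $P'$. Its monodromy is the function $x\mapsto\det(\psi_i(x_l))$, under a fixed identification $\mu_q\cong\Z/q$. These functions span $\Hom(\Lambda^nD,\mu_q)$, because $D/q$ is free.

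Suppose that $p=2$ and $0\leq j\leq n$. Let $\sigma$ be the sign representation of $C$, let $\sigma_1,\dots,\sigma_j$ be one-dimensional real representations of $D$, and put $V=\prod_i(1-\sigma_i)$. The module $E\wedge S^{(\sigma-1)\otimes V}$ lies in $P'$. Its monodromy is the unit of the Burnside ring of $D$ given by the action of $-1$ on $S^V$. The mark of this unit at a subgroup $H$ is $(-1)^{\dim V^H}$.

Modulo $2$, the dimension of $V^H$ is the number of subsets $I\subseteq\{1,\dots,j\}$ for which $\prod_{i\in I}\sigma_i$ is trivial on $H$. These subsets form a subgroup of $\F_2^j$. So the number is odd exactly when the $\sigma_i$ are linearly independent on $H$. It follows that the monodromy lies in $U^j$, and that its image in $\Hom(\Lambda^jD,\{\pm1\})$ is $\sigma_1\wedge\dots\wedge\sigma_j$. These forms span that group.

We conclude that $P'\cong\Hom(\Lambda^nD,\Z/q)$ if $p$ is odd. If $p=2$, then $P'$ is generated by the classes above and has order
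\[ |\Lambda^nD\otimes C|\ \prod_{j=0}^{n-1}|\Lambda^j(D/2)|. \]
If $q=2$, the representation spheres with $j=n$ can be used in place of the pullbacks of $\gamma_2$. The theorem now follows by induction from the isomorphisms
\[ \Lambda^{j+1}(C\times D)\cong\Lambda^{j+1}D\oplus(\Lambda^jD\otimes C).\qedhere \]
\end{proof}

\end{document}
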